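\documentclass[letterpaper,11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Lpq}{\mathcal{L}_{pqT}}

\title{Predicting Lexicographic Preferences and Decision Lists\\ with Few Mistakes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the prediction of a user's preferences when these follow an unknown lexicographic model involving only $k$ out of $n$ variables. The core of this task is attribute-efficient online learning of decision lists, a problem posed by Blum in 1990. Let $\sigma=k+\log n$. We show that, for every $\varepsilon>0$, a deterministic learner can guarantee $\sigma^{O(1)}$ mistakes, on any sequence of examples, using time $n^{O(\sigma^{\varepsilon})}$ per prediction. For $k\ge\log n$, previously published methods need an exponent nearly linear in $k$ to reach such a bound. If $2^{O(\sigma^{\varepsilon})}$ mistakes are allowed, the exponent falls to a power of $\log\sigma$. Lists of polylogarithmic length can thus be learned with polylogarithmically many mistakes in time $n^{(\log n)^{\varepsilon}}$, and with $n^{o(1)}$ mistakes in the almost polynomial time $n^{(\log\log n)^{O(1)}}$. The bounds extend to the preference language $\Lpq$ with arbitrary negated statements, and to conditional lexicographic models.
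\end{abstract}

\section{Introduction}

A system that acts for a user can elicit only a few of the user's preferences, and has to fill in the others. A common assumption is that the user ranks outcomes lexicographically. Wilson and George~\cite{WG} showed that, under this assumption, inference is polynomial for an expressive language of preference statements. Inference answers a question only when all the models that fit the input agree on it. In the remaining cases the system has to ask or to guess.

This paper is concerned with how often a system that guesses must be corrected. Outcomes may be described by a very large number $n$ of variables, while the user attends to only $k$ of them, so we would like the number of corrections to be polynomial in $k$ and $\log n$. Lexicographic models are closely related to \emph{decision lists}~\cite{Rivest,SM}, and for these there are two classical methods. One runs in polynomial time and makes $O(kn)$ mistakes. The other takes a vote among all consistent lists of length $k$; it makes $O(k\log n)$ mistakes and needs time $n^{O(k)}$. Whether polynomial time can be combined with $\mathrm{poly}(k,\log n)$ mistakes is the problem of \emph{attribute-efficient learning of decision lists}, raised by Blum~\cite{Blum90,Blum98} and by Valiant~\cite{Valiant}.

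We prove a new tradeoff between time and mistakes (Theorem~\ref{th:main}). Two of its consequences are shown below, together with the earlier bounds. Here $\sigma=k+\log n$, and $\varepsilon>0$ is an arbitrary constant, on which the hidden constants may depend.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c}
 & Mistakes & Time per prediction\\ \hline
Rivest, Littlestone (see~\cite{Blum98}) & $O(kn)$ & $n^{O(1)}$\\
Winnow~\cite{Lit88} & $2^{O(k)}\log n$ & $n^{O(1)}$\\
Voting among all lists & $O(k\log n)$ & $n^{O(k)}$\\
Klivans and Servedio~\cite{KS} & $2^{\tilde O(k^{1/3})}\log n$ & $n^{\tilde O(k^{1/3})}$\\ \hline
Corollary~\ref{cor:main}(i) & $\sigma^{O(1)}$ & $n^{O(\sigma^{\varepsilon})}$\\
Corollary~\ref{cor:main}(ii) & $2^{O(\sigma^{\varepsilon})}$ & $n^{(\log\sigma)^{O(1)}}$
\end{tabular}
\end{center}

The learners are deterministic, and the examples may be chosen by an adversary. When $k$ is at least a fixed positive power of $\log n$, either of our bounds improves on that of~\cite{KS} in both columns at once. We do not reach polynomial time, so Blum's problem in its strict form remains open.

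Previous work on general decision lists applies Winnow to a representation of the list as a polynomial threshold function. The degree of the representation determines the running time, and its weight determines the mistake bound. This is the method of Klivans and Servedio~\cite{KS}. Servedio, Tan and Thaler~\cite{STT} improved their tradeoff for larger running times. However, some lists of length $k$ need weight $2^{\Omega(k/r^2)}$~\cite{Beigel} and $2^{\Omega(\sqrt{k/r})}$~\cite{STT} in degree $r$, so weight polynomial in $k$ requires degree $\Omega(k/\log^2k)$. Better bounds are known when the labels in the list alternate only a few times~\cite{Valiant,NE}, including for private learning~\cite{BF}. Within the preference literature, Yaman et al.~\cite{Yaman} predict by voting among consistent lexicographic models, and Booth et al.~\cite{Booth} analyse the learning of conditional lexicographic models.

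Our approach does not use polynomial representations. We show that any long enough sequence of examples has a subsequence, with a short description, on which the list becomes much shorter. Several ingredients come from earlier work. We use voting among predictors that may abstain~\cite{Blum97,FSSW}, and multiplicative promotion of weights as in Winnow~\cite{Lit88}. Our filter is modelled on the successive removal of small sets in the product method of Impagliazzo and Williams~\cite{IW}. We describe a large set by a few greedily chosen members, as in sample compression~\cite{LW} and the method of Kleitman and Winston~\cite{KW}.

Section~\ref{sec:defs} defines the prediction problem. Section~\ref{sec:short} develops the shortening of lists, and Section~\ref{sec:bounds} derives the mistake bounds from it. In Section~\ref{sec:lang} these are applied to the language $\Lpq$ and to conditional lexicographic models. Section~\ref{sec:disc} discusses what is left open.

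\section{Lex Models, Prediction and Decision Lists}
\label{sec:defs}

In this section we define lexicographic models, the prediction task, and decision lists. Logarithms are to base $2$.

Consider $n$ variables, each with a finite domain of at least two values. An \emph{outcome} assigns a value to each variable. Following~\cite{WG}, a \emph{lex model} $\pi$ is a sequence $(Y_1,\ge_1),\ldots,(Y_k,\ge_k)$ of distinct variables, each with a total order on its domain. We have $\alpha\succ_\pi\beta$ if outcomes $\alpha$ and $\beta$ differ on some $Y_i$ and $\alpha$ has the better value on the first of these. We have $\alpha\succcurlyeq_\pi\beta$ if $\beta\succ_\pi\alpha$ fails.

\smallskip\noindent
\textbf{Prediction:} A learner is repeatedly shown a yes/no question. It predicts the answer, and is then told the correct one. Its \emph{mistake bound} is the largest number of wrong predictions, over all targets in the class considered and all sequences of questions.

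To see why inference does not suffice, suppose that the variables $X_1,\ldots,X_n$ record which facilities a hotel has, and that the user's model is just $(X_1,\,1>0)$. Let $\alpha_i$ be the hotel that has facility $i$ only. The user accepts all the statements $\alpha_1>\alpha_i$ with $i\ge2$. None of them follows from the other $n-2$, because the model $(X_i,\,1>0),(X_1,\,1>0)$ violates only $\alpha_1>\alpha_i$. A system that asks whenever it cannot infer would ask all $n-1$ questions.

\smallskip\noindent
\textbf{Decision lists:} Fix a set of $N\ge2$ \emph{tests}, including a special test $\top$. An \emph{example} is a set $x$ of tests containing $\top$, and test $v$ \emph{fires} on $x$ if $v\in x$. A \emph{decision list of length $\kappa$} is a sequence
\[
(v_1,b_1),\ldots,(v_\kappa,b_\kappa),(v_{\kappa+1},b_{\kappa+1}),
\]
where the $v_h$ are distinct tests, $v_{\kappa+1}=\top$, and each $b_h\in\{0,1\}$. It gives $x$ the label $b_h$, where $h$ is the least index with $v_h\in x$. For the usual decision lists over $n$ Boolean variables, the tests are $\top$ and the literals, so $N=2n+1$. A sequence of labelled examples is \emph{$\kappa$-consistent} if some list of length at most $\kappa$ gives all its labels; here $\kappa$ need not be an integer. We refer to the positions in a sequence as \emph{rounds}.

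For instance, take the tests ``$\alpha(Y)=y$ and $\beta(Y)=y'$\,'' for $y\ne y'$. Listing those for $Y_1$, then those for $Y_2$, and so on, gives a decision list for the question whether $\alpha\succcurlyeq_\pi\beta$.

Until Section~\ref{sec:lang}, $k$ denotes a known bound on the length of the target list, with $1\le k<N$. We put
\[
\lambda=\lceil\log N\rceil,\qquad \sigma=k+\lambda .
\]
We will need the classical polynomial algorithm (see~\cite{Blum98}), with an explicit constant.

\begin{lemma}
\label{le:classical}
There is a polynomial-time learner that makes at most $2N(k+1)\le 2N^2$ mistakes.
\end{lemma}

\begin{proof}
Keep the $2N$ rules $(v,b)$ in numbered levels, initially all in level $1$. Predict with a firing rule from the first level that has one, and after a mistake move that rule to the next level. By induction on $h$, the $h$th rule of the target never passes level $h$: if it is used at level $h$, then no earlier rule of the target fires, and so it is correct. Predictions are therefore made from levels $1,\ldots,k+1$ only, and each rule is moved at most $k+1$ times.
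\end{proof}

\section{Selectors and the Shortening of Decision Lists}
\label{sec:short}

We first reduce prediction to the task of picking out rounds that all have the same label. We then show how to pick out rounds on which the length of the list is divided by a given factor.

\subsection{Selectors and Voting}

\begin{definition}
A \emph{selector} is a deterministic procedure that reads examples $x_1,x_2,\ldots$ and decides, from $x_1,\ldots,x_t$ alone, whether to select round $t$.
\end{definition}

Two selectors are composed by running the second on the subsequence selected by the first. The result is again a selector.

\begin{lemma}
\label{le:voting}
Let $\calS$ be a finite set of selectors. Suppose that, for every $k$-consistent sequence of length $M$, some member of $\calS$ selects more than $1+\log|\calS|$ rounds, and all the rounds it selects have the same label. Then there is a learner that makes fewer than $M$ mistakes, and that makes each prediction by running the members of $\calS$ and taking a weighted vote.
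\end{lemma}

\begin{proof}
The learner stores the sequence of examples on which it has made a mistake. Each pair $(F,b)\in\calS\times\{0,1\}$ initially has one vote. Given an example $x$, call $(F,b)$ \emph{active} if $F$ selects $x$ when it is appended to the stored sequence. Each active pair casts its votes for $b$, and the learner follows the majority, predicting $0$ in the case of a tie. If it is right, nothing changes. If it is wrong, $x$ is stored, the active pairs that were wrong lose their votes, and the active pairs that were right have their votes doubled.

The total number of votes never increases, and so is at most $2|\calS|$. After $M$ mistakes, the hypothesis would give a pair that has never been wrong on a stored example, and whose votes have been doubled more than $1+\log|\calS|$ times. This pair alone would have more than $2|\calS|$ votes.
\end{proof}

\subsection{Filtering a Phase}

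For the rest of this section, fix an integer $L\ge1$ and put
\[
D=\lceil\sigma^{1/L}\rceil,\qquad E=2L^2+3L+1,\qquad g_i=D^{L-i}\quad(i=1,\ldots,L).
\]
Thus $D\ge2$ and $D^L\ge k+\lambda$. Fix also an integer $m>\max\{k,\,D(\lambda+2)\}$, and put
\[
s=m^{2L-1},\qquad z=sm^2,\qquad B=msz^L,\qquad M=mB=m^{E}.
\]
We will construct selectors that take $m$ rounds out of $M$, and divide the length of the list by $D$.

The $M$ rounds are split into $m$ consecutive \emph{phases} of $B$ rounds. A selector keeps a positive integer weight $w(v)$ for each test, which changes only between phases. For a set $H$ of tests, $w(H)$ is the sum of their weights, and $W$ is the total weight of all tests.

The idea is as follows. In each phase we find a test of the target that fires often, while the tests before it fire rarely, and we look at the rounds on which it fires. If few of the earlier tests appear there, the list has become shorter. If many appear, we have found a set of tests of small weight that contains a large part of the target, and we raise its weight. This cannot happen often. The main difficulty is to describe each such set with a number of bits that is proportional to the progress made. This is the purpose of Section~\ref{sub:thin}.

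Consider a single phase, with examples $x_1,\ldots,x_B$. We define sets of rounds $R_1\supseteq\cdots\supseteq R_{k+1}$, starting with $R_1=\{1,\ldots,B\}$. Given $R_j$, say that test $v$ is \emph{$j$-fresh} at round $t$ if it fires on fewer than $s$ of the rounds of $R_j$ before $t$. Define $R_{j+1}$ to be the set of those $t\in R_j$ for which the tests in $x_t$ that are $j$-fresh at $t$ have total weight at most $z^{-L}W$. Note that membership of $t$ in $R_j$ depends only on $w$ and $x_1,\ldots,x_t$.

Let $\Lambda_1=\emptyset$, and, for $2\le j\le k+1$, let $\Lambda_j$ be the set of tests that fire on fewer than $s$ rounds of $R_{j-1}$.

\begin{lemma}
\label{le:filter}
The following hold.
\begin{itemize}
\item[(i)] Each test in $\Lambda_j$ fires on fewer than $s$ rounds of $R_j$.
\item[(ii)] If $t\in R_j$ then $w(\Lambda_j\cap x_t)\le z^{-L}W$.
\item[(iii)] For any list of length $\kappa\le k$, with tests $v_1,\ldots,v_{\kappa+1}$, there exists $j\le\kappa+1$ such that $v_j$ fires on at least $s$ rounds of $R_j$, and $v_1,\ldots,v_{j-1}\in\Lambda_j$.
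\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are trivial for $j=1$. For $j\ge2$, (i) holds because $R_j\subseteq R_{j-1}$, and (ii) holds because the tests in $\Lambda_j$ are $(j-1)$-fresh throughout the phase.

For (iii), observe that there are at most $s$ rounds of $R_j$ at which a given test both fires and is $j$-fresh. The weight of the firing $j$-fresh tests, summed over all rounds of $R_j$, is therefore at most $sW$. Each round of $R_j\setminus R_{j+1}$ contributes more than $z^{-L}W$ to this sum, so $|R_j\setminus R_{j+1}|\le sz^L$. Hence $|R_{k+1}|\ge(m-k)sz^L\ge s$, and $v_{\kappa+1}=\top$ fires on at least $s$ rounds of $R_{\kappa+1}$. Let $j$ be the least index such that $v_j$ fires on at least $s$ rounds of $R_j$. If $h<j$ then $v_h$ fires on fewer than $s$ rounds of $R_h$, and $R_h\supseteq R_{j-1}$. Thus $v_h\in\Lambda_j$.
\end{proof}

\subsection{Thin Sets and Clusters}
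\label{sub:thin}

The definitions in this subsection are relative to a phase, its weights, and an index $j\le k+1$. For non-empty $S\subseteq R_j$, let $\Lambda(S)$ be the set of tests in $\Lambda_j$ that fire on every round of $S$.

\begin{definition}
Let $1\le i\le L$. A non-empty set $S\subseteq R_j$ is \emph{$i$-thin} if $w(\Lambda(S))\le z^{-i|S|}\,W$. For $Q\subseteq R_j$, define
\[
H_i(Q)=\bigcup\{\Lambda(S)\,:\,S\subseteq Q,\ |S|=g_i,\ S\text{ is $i$-thin}\}.
\]
If $\Lambda(S)\ne\emptyset$, the \emph{$i$-cluster} of $S$ is
\[
C_i(S)=\{t\in R_j\,:\,w(\Lambda(S)\cap x_t)\ge z^{-i}\,w(\Lambda(S))\}.
\]
\end{definition}

Both kinds of set are small.

\begin{lemma}
\label{le:small}
(i) $|C_i(S)|\le sz^i$. (ii) If $|Q|\le sz^{i-1}$ then $w(H_i(Q))\le m^{-2g_i}W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:filter}(i), $\sum_{t\in R_j}w(\Lambda(S)\cap x_t)\le s\,w(\Lambda(S))$, which gives (i). In (ii), $H_i(Q)$ is a union of at most $|Q|^{g_i}$ sets, each of weight at most $z^{-ig_i}W$. Its weight is thus at most $(s/z)^{g_i}W=m^{-2g_i}W$.
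\end{proof}

The next lemma shows that, if a test of $\Lambda_j$ escapes $H_i(Q)$, then its rounds in $Q$ lie in a cluster with a short description.

\begin{lemma}
\label{le:cluster}
Let $Q\subseteq R_j$ and $v\in\Lambda_j\setminus H_i(Q)$, and suppose that $Q_v=\{t\in Q: v\in x_t\}$ is non-empty. Then there exists $S\subseteq Q_v$ with $1\le|S|<g_i$ and $Q_v\subseteq C_i(S)$. In particular, $i<L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:filter}(ii), every singleton subset of $Q_v$ is $i$-thin. Among the $i$-thin subsets of $Q_v$ with at most $g_i$ elements, choose one, $S$, of largest size. We have $v\in\Lambda(S)$, so $C_i(S)$ is defined. Also $|S|\ne g_i$, since $v\notin H_i(Q)$. Thus $1\le|S|<g_i$, which implies $i<L$ because $g_L=1$.

Clearly $S\subseteq C_i(S)$. If $t\in Q_v\setminus S$, then $S\cup\{t\}$ is not $i$-thin, by the choice of $S$. Hence
\[
w(\Lambda(S)\cap x_t)=w(\Lambda(S\cup\{t\}))>z^{-i(|S|+1)}W\ge z^{-i}w(\Lambda(S)),
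\]
and so $t\in C_i(S)$.
\end{proof}

\subsection{Instructions}

A selector will follow one instruction in each phase. There are two kinds.

A \emph{promotion of stage $i$}, where $1\le i\le L$, is carried out when the phase has ended. It specifies an index $j\le k+1$, and \emph{names} a set $Q\subseteq R_j$, as follows.
\begin{itemize}
\item If $i=1$, it is a pair $(j,v)$, where $v$ is a test. It names the first $s$ rounds of $R_j$ on which $v$ fires, or all such rounds if there are fewer.
\item If $i\ge2$, it is a pair $(j,S)$, where $S\subseteq\{1,\ldots,B\}$ and $1\le|S|<g_{i-1}$. It names $C_{i-1}(S)$ if $S\subseteq R_j$ and $\Lambda(S)\ne\emptyset$, and names $\emptyset$ otherwise.
\end{itemize}
Its effect is to multiply the weight of each test in $H_i(Q)$ by $m^{g_i}$. We say that these tests are \emph{promoted}, and call $g_i$ the \emph{gain} of the promotion.

A \emph{final instruction} is a triple $(j,U,t_0)$, where $j\le k+1$, $U$ is a non-empty set of at most $L$ tests, and $1\le t_0\le B$. It selects the first $m$ rounds $t\ge t_0$ of $R_j$ such that $U\subseteq x_t$, or all such rounds if there are fewer. These decisions can be taken as the examples arrive.

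\begin{lemma}
\label{le:instructions}
(i) A promotion multiplies $W$ by at most $1+1/m$. (ii) There are at most $M^{Dg_i}$ promotions of stage $i$, and at most $MN^L$ final instructions.
\end{lemma}

\begin{proof}
A promotion of stage $i$ names a set of at most $sz^{i-1}$ rounds; for $i\ge2$ this is Lemma~\ref{le:small}(i). By Lemma~\ref{le:small}(ii), the total weight increases by at most $m^{g_i}m^{-2g_i}W\le W/m$.

There are $k+1\le m$ choices of $j$. In stage $1$, the number of choices of $v$ is $N\le2^{\lambda}\le B^{Dg_1}$, since $Dg_1=D^L\ge\lambda$. In stage $i\ge2$, the number of choices of $S$ is at most $B^{g_{i-1}}=B^{Dg_i}$. In both cases the total is at most $mB^{Dg_i}\le M^{Dg_i}$. The number of final instructions is at most $mN^LB=MN^L$.
\end{proof}

We can now show that every phase allows progress of one kind or the other.

\begin{proposition}
\label{pr:phase}
Suppose that a phase is labelled by a list of length $\kappa\le k$, with tests $v_1,\ldots,v_{\kappa+1}$. For any weights, at least one of the following holds:
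\begin{itemize}
\item[(a)] some promotion promotes more than $\kappa/D$ of the tests $v_1,\ldots,v_\kappa$;
\item[(b)] some final instruction selects $m$ rounds, which form a $(\kappa/D)$-consistent sequence.
\end{itemize}
\end{proposition}

\begin{proof}
Take $j$ as in Lemma~\ref{le:filter}(iii). We call $v_1,\ldots,v_{j-1}$ the \emph{earlier} tests; they all belong to $\Lambda_j$. Let $A_1$ consist of the first $s$ rounds of $R_j$ on which $v_j$ fires. Say that stage $i$ is \emph{reached} if there are a promotion of stage $i$ with index $j$, naming a set $Q$, and a set $U\ni v_j$ of at most $i$ tests, such that the set
\[
A=\{t\in A_1: U\subseteq x_t\}\quad\text{satisfies}\quad A\subseteq Q\ \text{ and }\ |A|\ge m^{2(L-i)+1}.
\]
Stage $1$ is reached, using the promotion $(j,v_j)$ and $U=\{v_j\}$. Let $i\le L$ be the largest stage reached, let $Q$, $U$ and $A$ be as above, and put $H=H_i(Q)$. If $H$ contains more than $\kappa/D$ earlier tests then (a) holds. We assume that it does not, and prove (b).

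We claim that each earlier test $v\notin H$ fires on fewer than $m^{2(L-i)-1}$ rounds of $A$. Suppose that some such $v$ fires on at least this many. Then it fires on some round of $Q$. By Lemma~\ref{le:cluster}, $i<L$, and there is a set $S$ with $1\le|S|<g_i$ such that $C_i(S)$ contains every round of $Q$ on which $v$ fires. The pair $(j,S)$ is a promotion of stage $i+1$ that names $C_i(S)$. Together with $U\cup\{v\}$, it shows that stage $i+1$ is reached, which contradicts the choice of $i$.

Call a round of $A$ \emph{spoiled} if an earlier test outside $H$ fires on it. By the claim, and since $k<m$, there are fewer than $m^{2(L-i)}$ spoiled rounds. But $A$ contains $m^{2(L-i)}$ disjoint blocks, each consisting of $m$ consecutive elements of $A$. Some block therefore has no spoiled round; let $t_0$ be its first round. Since $v_j\in U$, the set $A$ is an initial segment of $\{t\in R_j:U\subseteq x_t\}$, and so the final instruction $(j,U,t_0)$ selects exactly this block.

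On each round of the block, $v_j$ fires, and no earlier test outside $H$ does. The labels are thus given by the rules $(v_h,b_h)$ with $h<j$ and $v_h\in H$, in their original order, followed by $(\top,b_j)$. This list has length at most $\kappa/D$.
\end{proof}

\subsection{Shortening a List}

Let $G=D(\lambda+2)/\log m$, and note that $G<m$. A \emph{program} is a possibly empty sequence of promotions whose gains sum to at most $G$, followed by a final instruction. Each gain is at least $1$, so a program has at most $m$ instructions. It defines a selector, which starts with all weights equal to $1$ and follows the $p$th instruction in the $p$th phase. Rounds are selected only in the phase of the final instruction.

\begin{theorem}
\label{th:shorten}
There are at most $M\cdot2^{7ED^2\lambda}$ programs. For every $\kappa\le k$ and every $\kappa$-consistent sequence of length $M=m^E$, some program selects exactly $m$ rounds, and these form a $(\kappa/D)$-consistent sequence.
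\end{theorem}

\begin{proof}
There are at most $2^{G}$ sequences of positive integers with sum at most $G$, and the gain of a promotion determines its stage. By Lemma~\ref{le:instructions}(ii), the number of programs is at most $(2M^D)^{G}\cdot MN^L$. Using $\log M=E\log m$ and $\lambda+2\le3\lambda$, we have
\[
\log\bigl((2M^D)^GN^L\bigr)\le D(\lambda+2)(1+DE)+L\lambda\le 7ED^2\lambda .
\]

For the second part, we can assume that $\kappa$ is the length of a list that labels the sequence. Go through the phases in order, applying Proposition~\ref{pr:phase} to this list and the current weights. If (b) holds, use that final instruction and stop. Otherwise, use a promotion given by (a).

Suppose that each of the first $p$ phases, where $1\le p\le m$, ends with a promotion, and let $g$ be the sum of their gains. Then $\kappa\ge1$. By Lemma~\ref{le:instructions}(i), the total weight is at most $N(1+1/m)^m<4N$, so $\log w(v)\le\lambda+2$ for every test $v$. Weights start at $1$ and never decrease, so (a) gives
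\[
\frac{\kappa}{D}\,g\log m\ \le\ \sum_{h=1}^{\kappa}\log w(v_h)\ \le\ \kappa(\lambda+2).
\]
Thus $p\le g\le G<m$. It follows that we stop in one of the $m$ phases, and that the instructions used form a program.
\end{proof}

\section{Mistake Bounds and Running Times}
\label{sec:bounds}

After $L$ applications of Theorem~\ref{th:shorten}, only the default rule of the list remains. Together with Lemma~\ref{le:voting}, this gives our main result.

\begin{theorem}
\label{th:main}
Let $\sigma=k+\lceil\log N\rceil$, and let $L$ be an integer with $1\le L\le\sigma$. There is a deterministic learner for decision lists of length at most $k$ over $N$ tests that makes at most
\[
\sigma^{12(6L^2)^L}
\]
mistakes, and uses time $N^{O(L^3\sigma^{2/L})}$ per prediction. The constant in the exponent is absolute.
\end{theorem}

\begin{proof}
Define $D$ and $E$ as before. We have $D\le\sigma$, $D\le2\sigma^{1/L}$ and $E\le6L^2$. Put $m_0=9LED^2\sigma$, and $m_\ell=m_{\ell-1}^{E}$ for $\ell=1,\ldots,L$. Then $m_0\le54\sigma^6\le\sigma^{12}$, so it is sufficient to make at most $m_L$ mistakes. If $m_L\ge2N^2$ we use Lemma~\ref{le:classical}. We can thus assume that $m_L<2N^2$, and hence that $\log m_\ell\le3\lambda$ for all $\ell$.

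Each $m_\ell$ exceeds $\max\{k,D(\lambda+2)\}$. Let $\calS_\ell$ be the set of selectors defined by programs with $m=m_{\ell-1}$, and thus with $M=m_\ell$. Let $\calS$ consist of all compositions in which a member of $\calS_L$ is followed by a member of $\calS_{L-1}$, and so on down to $\calS_1$. By Theorem~\ref{th:shorten},
\[
\log|\calS|\le L(7ED^2+3)\lambda\le8LED^2\lambda<m_0-1 .
\]
Consider any $k$-consistent sequence of length $m_L$. Applying Theorem~\ref{th:shorten} $L$ times, we obtain a member of $\calS$ that selects exactly $m_0$ rounds, forming a $(k/D^L)$-consistent sequence. Since $k/D^L<1$, these rounds are labelled by a list of length $0$, and so all have the same label. Lemma~\ref{le:voting} gives a learner with fewer than $m_L$ mistakes.

It remains to bound the time. The selectors are run on sequences of length less than $2N^2$, and their weights are integers less than $4N$. The sets $R_j$, $\Lambda_j$ and $C_i(S)$ can therefore be computed in time polynomial in $N$. To compute $H_i(Q)$ we examine at most $M^{g_i}\le M^G=2^{ED(\lambda+2)}$ subsets of $Q$. Each member of $\calS$ can thus be run in time $N^{O(ED)}$. There are $N^{O(LED^2)}$ members, and $LED^2=O(L^3\sigma^{2/L})$.
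\end{proof}

\begin{corollary}
\label{cor:main}
For each fixed $\varepsilon\in(0,1]$, decision lists of length at most $k$ over $N$ tests can be learned
\begin{itemize}
\item[(i)] with $\sigma^{O(1)}$ mistakes, in time $N^{O(\sigma^{\varepsilon})}$ per prediction;
\item[(ii)] with $2^{O(\sigma^{\varepsilon})}$ mistakes, in time $N^{O((\log\sigma)^{3+10/\varepsilon})}$ per prediction.
\end{itemize}
\end{corollary}

\begin{proof}
If $\sigma$ is bounded by a constant depending on $\varepsilon$, we use $L=1$; so assume that $\sigma$ is large. For (i), take $L=\lceil2/\varepsilon\rceil$. For (ii), take
\[
L=\Bigl\lfloor\frac{\varepsilon\log\sigma}{4\log\log\sigma}\Bigr\rfloor .
\]
Then $(6L^2)^L\le(\log\sigma)^{3L}\le\sigma^{3\varepsilon/4}$, which gives the mistake bound. Also $L\le\log\sigma$ and $L\ge\varepsilon\log\sigma/(5\log\log\sigma)$, so $L^3\sigma^{2/L}\le(\log\sigma)^{3+10/\varepsilon}$.
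\end{proof}

If $k$ is polylogarithmic in $N$ then so is $\sigma$. Rescaling $\varepsilon$, we obtain the following.

\begin{corollary}
\label{cor:polylog}
Fix $a\ge1$ and $\varepsilon\in(0,1)$. Decision lists of length at most $(\log N)^a$ can be learned with $(\log N)^{O(1)}$ mistakes in time $N^{O((\log N)^{\varepsilon})}$ per prediction. They can also be learned with $2^{O((\log N)^{\varepsilon})}=N^{o(1)}$ mistakes in time $N^{(\log\log N)^{O(1)}}$ per prediction.
\end{corollary}

\section{The Language $\Lpq$ and Conditional Lexicographic Models}
\label{sec:lang}

We now return to preferences. In this section there are $n$ variables, each with at most $d$ values, and $k$ bounds the number of variables in the user's lex model.

\subsection{Predicting Statements of $\Lpq$}

We recall the language from~\cite{WG}. A statement $\phi\in\Lpq$ has the form $p\rhd q\parallel T$, where $p$ and $q$ are partial assignments and $T$ is a set of variables that neither of them assigns. Let $\phi^*$ be the set of pairs of outcomes $(\alpha,\beta)$ that extend $p$ and $q$, respectively, and agree on $T$. Statements are of three types. A lex model $\pi$ satisfies a \emph{non-strict} statement if $\phi^*\subseteq{\succcurlyeq_\pi}$, and a \emph{fully strict} statement if $\phi^*\subseteq{\succ_\pi}$. It satisfies a \emph{weakly strict} statement if $\phi^*\subseteq{\succcurlyeq_\pi}$ and some pair of $\phi^*$ is in $\succ_\pi$.

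Let $R_\phi$ and $S_\phi$ be the sets of variables assigned by $p$ and by $q$, respectively, leaving out those to which both give the same value. For a variable $Y$, let $\phi^{\downarrow Y}=\{(\alpha(Y),\beta(Y)):(\alpha,\beta)\in\phi^*\}$. This relation can be read off directly from $p$, $q$ and $T$. We use the following characterisation of satisfaction.

\begin{proposition}[{Wilson and George~\cite[Sections 3.7 and 4.1]{WG}}]
\label{pr:WG}
Let $\pi=(Y_1,\ge_1),\ldots,(Y_k,\ge_k)$. Then $\phi^*\subseteq{\succcurlyeq_\pi}$ if and only if $\phi^{\downarrow Y_i}\subseteq{\ge_i}$ for every $i$ such that none of $Y_1,\ldots,Y_{i-1}$ is in $R_\phi\cap S_\phi$. Given that this holds, $\pi$ satisfies a fully strict $\phi$ if and only if some $Y_i$ is in $R_\phi\cap S_\phi$, and satisfies a weakly strict $\phi$ if and only if some $Y_i$ is in $R_\phi\cup S_\phi$.
\end{proposition}

\begin{theorem}
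\label{th:Lpq}
Let $\rho=kd+\log n$, and fix $\varepsilon>0$. Suppose that each question asks whether the user's lex model satisfies a given statement of $\Lpq$, or the negation of one. The answers can be predicted with $\rho^{O(1)}$ mistakes in time $(nd)^{O(\rho^{\varepsilon})}$ per question, and with $2^{O(\rho^{\varepsilon})}$ mistakes in time $(nd)^{O((\log\rho)^{c})}$ per question, where $c$ depends only on $\varepsilon$.
\end{theorem}

\begin{proof}
A question about $\neg\phi$ is handled by reversing the prediction for $\phi$. We turn $\phi$ into an example, using $\top$ and the following tests:
\begin{itemize}
\item $[y,y']_Y$, for distinct values $y,y'$ of $Y$, which fires if $(y,y')\in\phi^{\downarrow Y}$;
\item $\mathrm{Dec}_Y$, which fires if $Y\in R_\phi\cap S_\phi$;
\item $\mathrm{Weak}_Y$, which fires if $\phi$ is weakly strict and $Y\in R_\phi\cup S_\phi$;
\item $\mathrm{NonStrict}$, which fires if $\phi$ is non-strict.
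\end{itemize}
There are at most $nd^2+2$ tests. Given the user's model, form a list as follows. For each $Y_i$ in turn, write down the rules $([y,y']_{Y_i},0)$ for all $y'>_iy$, followed by $(\mathrm{Dec}_{Y_i},1)$. After all of these, write down $(\mathrm{Weak}_{Y_i},1)$ for each $i$, then $(\mathrm{NonStrict},1)$, and finally $(\top,0)$.

By Proposition~\ref{pr:WG}, the first part of the list gives label $0$ exactly when $\phi^*\not\subseteq{\succcurlyeq_\pi}$. Otherwise, it gives label $1$ if some $Y_i$ is in $R_\phi\cap S_\phi$, in which case $\phi$ is satisfied whatever its type. If no rule of the first part fires, then $\phi$ is satisfied exactly when it is non-strict, or is weakly strict with some $Y_i$ in $R_\phi\cup S_\phi$. This is what the remaining rules check. The list has length at most $kd^2+1$, so $\sigma=O(\rho^2)$, and Corollary~\ref{cor:main} applies after rescaling $\varepsilon$.
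\end{proof}

\subsection{Conditional Lexicographic Models}

A \emph{conditional lexicographic model}~\cite{Wilson09,Booth} is a rooted tree in which each node has a variable and a total order on its domain, with no variable repeated along a branch. A node has either a single child, used for all values of its variable, or at most one child for each value. To compare two outcomes, we start at the root. If they differ on the variable of the current node, its order decides between them. If they agree, we move to the child for their common value; if there is none, they are equally good.

We use a result of Blum~\cite{Blum92}, in the form given in~\cite{KS}: a Boolean decision tree with $\ell$ leaves is equivalent to a decision list of length at most $\ell$ whose tests are conjunctions of at most $\log\ell$ literals.

\begin{theorem}
\label{th:trees}
The bounds of Theorem~\ref{th:Lpq}, with $\rho=rd+\log n$, also hold for predicting comparisons $\alpha\succcurlyeq\beta$ between outcomes under a conditional lexicographic model with at most $r$ nodes.
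\end{theorem}

\begin{proof}
Describe $(\alpha,\beta)$ by the Boolean attributes ``$\alpha(Y)=y$ and $\beta(Y)=y'$\,'', of which there are at most $nd^2$. Replace each node of the model by a chain of tests of these attributes. The chain first tries the pairs with $y\ne y'$, each leading to a leaf. If the node has separate children for its values, it then tries the pairs with $y=y'$; otherwise it continues to the single child. No subtree is duplicated, so we obtain a decision tree with at most $\ell=rd^2+1$ leaves. By Blum's result, this is a list of length at most $\ell$ over $N=(nd)^{O(\log\ell)}$ tests. We have $\sigma=O(\rho^2)$ and $\log\ell=O(\log\rho)$, and so Corollary~\ref{cor:main} applies, again after rescaling $\varepsilon$.
\end{proof}

The same argument learns any decision tree with $\ell$ leaves over $n$ Boolean variables with $(\ell+\log n)^{O(1)}$ mistakes, in time $n^{O((\ell+\log n)^{\varepsilon})}$. The corresponding bounds in~\cite{KS} are $2^{\tilde O(\ell^{1/3})}\log n$ and $n^{\tilde O(\ell^{1/3})}$.

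\section{Discussion}
\label{sec:disc}

We have shown that lexicographic preferences can be predicted with a number of mistakes polynomial in the size of the user's model, while the exponent of the running time is an arbitrarily small power of that size. The limits known for polynomial threshold representations therefore do not apply to the learning problem itself.

Some assumptions are easily relaxed. If $k$ is unknown, we can double an estimate of it, and restart, whenever the mistake bound is exceeded. If the user gives $e$ answers that disagree with the model, we can restart a learner with mistake bound $M$ after every $M+1$ mistakes. Each completed run contains one of these answers, so there are at most $(e+1)(M+1)$ mistakes in all. Littlestone's conversion~\cite{Lit89} also turns our mistake bounds into sample bounds for PAC learning under arbitrary distributions.

The results are asymptotic. The degree of the polynomial in Corollary~\ref{cor:main}(i) is $(1/\varepsilon)^{O(1/\varepsilon)}$, and we claim no improvement when $k=(\log n)^{o(1)}$. The degree grows because each application of Theorem~\ref{th:shorten} raises the number of rounds to the power $E$. If the length of a list could be halved with a similarly small family of selectors, while multiplying the number of rounds by only $\sigma^{O(1)}$, then both the mistake bound and the running time would be quasi-polynomial. We do not know whether this is possible. Nor do we know whether $N^{o(1)}$ mistakes can be guaranteed in polynomial time for all lists of polylogarithmic length.

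\end{document}
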